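\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\numberwithin{equation}{section}

\def\div{\mathop{\mathrm{div}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\db}{\bar\partial}
\newcommand{\Av}{\mathrm M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{\bfseries\Large Unique continuation, regularity and nonexistence\\
for the $p$-Laplace system:\\ the plane and axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
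\maketitle

\begin{abstract}
For every $1<p<\infty$ and every $m\geq1$, we prove that a nonconstant $p$-harmonic map from a
planar domain to $\R^m$ has isolated critical points. More generally, a nontrivial solution of
\[
-\Delta_pu=g,\qquad |g|\leq K\big(|u|^{p-1}+|Du|^{p-1}\big),
\]
vanishes together with its gradient only on a discrete set, and never to infinite order. The scalar
theory rests on Beltrami equations, whose representation theorems are not available for systems. We
replace them by explicit plurisubharmonic functions on $\C^m$, for whose Levi forms the gradient is a
quasiregular curve. The same argument shows that, for planar systems and all $p>1$, the stress field
$|Du|^{p-2}Du$ lies in $W^{1,2}_{\loc}$ whenever $g\in L^2_{\loc}$. We deduce unique continuation for
axially symmetric systems in all dimensions and a Liouville-type theorem for critical systems.
\end{abstract}

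\setcounter{tocdepth}{1}
\tableofcontents

\section[Introduction: a plurisubharmonic reduction and main results]{Introduction: a plurisubharmonic
reduction\\ and main results}
\label{sec:intro}

The subject of this paper is unique continuation for the $p$-Laplace system
\begin{equation}\label{eq:main}
-\Delta_pu=g\quad\mbox{in }\Omega,\qquad \Delta_pu=\div\big(|Du|^{p-2}Du\big).
\end{equation}
Here $\Omega\subset\R^N$ is a domain, $1<p<\infty$, $u$ takes values in $\R^m$, and $|Du|$ is the
Euclidean norm of the gradient matrix. Weak solutions $u\in W^{1,p}_{\loc}$ belong to
$C^{1,\alpha}_{\loc}$, for some $\alpha>0$, whenever $g$ is locally bounded; see Uhlenbeck \cite{Uh}
and Tolksdorf \cite{To} for $g=0$, and \cite{DKS} in general. When $g=0$ they are called $p$-harmonic
maps, and they are real analytic wherever $Du\neq0$. Unique continuation is thus a question about the
size of the sets
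\[
Z=\{Du=0\},\qquad \Sigma_0=Z\cap\{u=0\}.
\]

The answer is known for one equation in two variables. By Bojarski and Iwaniec \cite{BI}, Alessandrini
\cite{Al} and Manfredi \cite{Man}, a nonconstant planar $p$-harmonic function has isolated critical
points. Drift terms were studied by Guo and Kar \cite{GK}. Recently Mercuri \cite{M1,M2} treated all
source terms with
\begin{equation}\label{eq:growth}
|g|\leq K\big(|u|^{p-1}+|Du|^{p-1}\big)\qquad\mbox{a.e.\ in }\Omega,\qquad K\in L^\infty_{\loc}(\Omega),
\end{equation}
and derived nonexistence and compactness theorems for critical problems, in the plane and under axial
symmetry.

This theory has two restrictions, $N=2$ and $m=1$. We remove the second one, for every $p$. To our
knowledge, for $m\geq2$ and $p\neq2$ it was not known whether a nonconstant planar $p$-harmonic map can
be constant on an open set. We do not remove the first restriction: without symmetry, unique
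continuation in dimension $N\geq3$ remains open even for $m=1$ and $g=0$.

\subsection*{A plurisubharmonic reduction}

Let $N=2$, $z=x_1+ix_2$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$. As in \cite{BI}, consider
\begin{equation}\label{eq:V}
V=|Du|^{\frac{p-2}2}(u_{x_1}-iu_{x_2})\in\C^m .
\end{equation}
For $g=0$ the system becomes, away from $Z$,
\begin{equation}\label{eq:Vhom}
\db V=-\kappa\,(\partial\log|V|)\,\overline V,\qquad \kappa=\frac{p-2}p\in(-1,1).
\end{equation}
It follows that $|\db V|\leq k|\partial V|$ with $k=|\kappa|/(2-|\kappa|)<1$. If $m=1$, then $V$ is
quasiregular, and its zeros are isolated. If $m\geq2$, the coefficient $\partial\log|V|$ mixes all the
components, and the inequality holds only for the vector as a whole. It then says that $V$ is a
quasiregular curve in the sense of Pankka \cite{Pa}. This is not enough: by an example of Iwaniec,
Verchota and Vogel \cite{IVV}, see also \cite{Pa}, a nonconstant quasiregular curve in $\C^2$ can be
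constant on a half-plane.

What \eqref{eq:Vhom} adds is that $\db V$ points in the direction $\overline V$. To use this we change
the metric of the target. With $V\cdot V=\sum V_j^2$, set
\[
\Pi(V)=\frac1{2\pi}\int_0^{2\pi}h\big(|V|^4-|V\cdot V|^2\sin^2t\big)\,dt .
\]
We show that $\Pi$ is plurisubharmonic as soon as $\lambda h'(\lambda)$ is nonnegative and nondecreasing,
and that its Levi form $\cL$ satisfies, along solutions of \eqref{eq:Vhom},
\[
\cL(\db V)\leq k^2\,\cL(\partial V).
\]
The constant $k$ does not depend on $h$. Since $\cL(\partial V)-\cL(\db V)$ is a divergence, each $h$
gives an energy estimate. Taking $h$ closer and closer to a logarithm, we obtain
\begin{equation}\label{eq:cacc}
\int_\Omega\eta^2\,\big|\nabla|Du|^s\big|^2\leq C(p)\int_\Omega|\nabla\eta|^2\,|Du|^{2s},
\qquad \eta\in C_c^\infty(\Omega),\quad 0<s\leq p,
\end{equation}
with a constant independent of $s$. As $s\to0$, this puts the characteristic function of $Z$ in
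$W^{1,2}_{\loc}$, and weak unique continuation follows.

Testing Jacobians against nearly logarithmic weights is a known route to discreteness theorems, see
Manfredi and Villamor \cite{MV} and Onninen and Zhong \cite{OZ}. For $h=\log$, the function $\Pi$ is, up
to constants, the logarithm of the classical Lie norm. The new point is the formula for $\cL$ in
Lemma~\ref{lem:levi}. Source terms are handled by a small perturbation of $V$ in $\C^{3m}$ and by letting
$h$ depend on $|u|$. The latter takes the place of the Riccati transform of \cite{M1,M2}.

\subsection*{Unique continuation in the plane for all $p>1$ and $m\geq1$}

A subset of $\Omega$ is called discrete if it has no accumulation point in $\Omega$.

\begin{thmletter}[Unique continuation in the plane]\label{thm:plane}
Let $1<p<\infty$, $m\geq1$, let $\Omega\subset\R^2$ be a domain, and let
$u\in C^{1,\alpha}_{\loc}(\Omega;\R^m)$, $u\not\equiv0$, be a weak solution of \eqref{eq:main}, with $g$
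satisfying \eqref{eq:growth}.
\begin{enumerate}
\item[(i)] The set $\Sigma_0$ is discrete. In particular $\{u=0\}$ has measure zero.
\item[(ii)] For every $z_0\in\Omega$ there are $c,M>0$ such that
\[
\int_{B_\rho(z_0)}|u|^p\geq c\,\rho^M\qquad\mbox{for all small }\rho>0 .
\]
\item[(iii)] If $|g|\leq K|Du|^{p-1}$ and $u$ is not constant, then $Z$ is discrete.
\end{enumerate}
\end{thmletter}

For $m=1$, parts (i) and (ii) are contained in \cite[Theorem A]{M2}. For planar $p$-harmonic maps, the
closest earlier works known to us are those of Adamowicz \cite{Ad} and of Iwaniec, Koski and Onninen
\cite{IKO}. They use the system for the complex gradients to study level curves, Jacobians and
univalence, under additional hypotheses on the map.

\begin{corollary*}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] A $p$-harmonic map from a planar domain to $\R^m$ is real analytic outside a discrete set.
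Two such maps that agree on a nonempty open set agree everywhere.
\item[(ii)] A nonconstant $p$-harmonic map of class $C^{1,\alpha}_{\loc}$ from a smooth connected
Riemannian surface to a smooth Riemannian manifold has a discrete critical set.
\end{enumerate}
\end{corollary*}

Theorem \ref{thm:plane} and its corollary are proved in Section \ref{sec:uc}.

\subsection*{Regularity of the stress field}

The argument of \cite{M2} starts from the theorem of Cianchi and Maz'ya \cite{CM1} that, for $m=1$ and
every $p>1$, the stress field belongs to $W^{1,2}_{\loc}$ if $g\in L^2_{\loc}$. For systems this was
proved for $p>\frac32$ in \cite{CM2}, and for $p>4-2\sqrt2$ by Balci, Cianchi, Diening and Maz'ya
\cite{BCDM}, in every dimension. The last threshold is sharp for the pointwise inequality used there.
Our method shows that in the plane there is no threshold.

\begin{thmletter}[Second-order regularity in the plane]\label{thm:reg}
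Let $1<p<\infty$, $m\geq1$, $\Omega\subset\R^2$, and let $u\in W^{1,p}_{\loc}(\Omega;\R^m)$ be a weak
solution of \eqref{eq:main}.
\begin{enumerate}
\item[(i)] If $g\in L^2_{\loc}(\Omega)$, then $|Du|^{p-2}Du\in W^{1,2}_{\loc}(\Omega)$.
\item[(ii)] If $g=0$, then $|Du|^{s-1}Du\in W^{1,2}_{\loc}(\Omega)$ for every $s>0$, and \eqref{eq:cacc}
holds. In particular $u\in W^{2,2}_{\loc}(\Omega)$.
\end{enumerate}
\end{thmletter}

The range $s>0$ cannot be enlarged: $Du/|Du|$ is not in $W^{1,2}$ near a saddle point of a $p$-harmonic
function. Theorem \ref{thm:reg} is proved in Section \ref{sec:reg}.

\subsection*{Axial symmetry and higher dimensions}

For $N\geq3$ write $x=(x',x_N)$, $r=|x'|$ and $A=\{r=0\}$. We call a domain axially symmetric if it is
invariant under the rotations about $A$, and a map axially symmetric if $u(x)=U(r,x_N)$.

\begin{thmletter}[Unique continuation under axial symmetry]\label{thm:axial}
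Let $N\geq3$, $1<p<\infty$, $m\geq1$, and let $\Omega\subset\R^N$ be an axially symmetric domain. Let
$u\in C^{1,\alpha}_{\loc}(\Omega;\R^m)$, $u\not\equiv0$, be an axially symmetric weak solution of
\eqref{eq:main}, with $g$ satisfying \eqref{eq:growth}. Then each compact subset of $\Omega\setminus A$
meets only finitely many orbits contained in $\Sigma_0$, the set $\{u=0\}$ has measure zero, and $u$
vanishes to infinite order at no point of $\Omega\setminus A$.
\end{thmletter}

The scalar case is due to Mercuri \cite[Theorem B]{M2}, whose reduction to a meridian half-plane we
follow in Section \ref{sec:axial}.

\subsection*{Nonexistence for critical systems}

Let $1<p<N$, $p^*=\frac{Np}{N-p}$ and $H=\{x_N>0\}$. We denote by $\mathcal D_0^{1,p}(H;\R^m)$ the
completion of $C_c^\infty(H;\R^m)$ in the norm $\|Du\|_{L^p}$.

\begin{thmletter}[Nonexistence in the half-space]\label{thm:nonex}
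Let $N\geq2$, $1<p<N$, and let $F\in C^1(\R^m)$ satisfy $F(0)=0$ and $|\nabla F(y)|\leq C|y|^{p^*-1}$.
Let $u\in\mathcal D_0^{1,p}(H;\R^m)$ be a weak solution of
\[
-\Delta_pu=\nabla F(u)\qquad\mbox{in }H
\]
that is bounded on bounded sets. If $N\geq3$, assume that $u$ is axially symmetric. Then $u\equiv0$.
\end{thmletter}

For the scalar critical equation, this is due to Esteban and Lions \cite{EL} when $p=2$ and to Mercuri
and Willem \cite{MW} when $u\geq0$, in both cases without symmetry. For sign-changing solutions it is
proved in \cite[Theorem B]{M1} and \cite[Theorem C(i)]{M2}. The general scalar case is a conjecture of
Farina, Mercuri and Willem \cite{FMW}, which we leave open. Theorem \ref{thm:nonex} is proved in
Section \ref{sec:nonex}.

\section{A Beltrami-type system and its potentials}
\label{sec:system}

For $Y,W\in\C^n$ we write $Y\cdot W=\sum Y_jW_j$ and $\langle W,Y\rangle=W\cdot\overline Y$. In Sections
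\ref{sec:system}--\ref{sec:reg} we have $N=2$, and $C$ depends only on $p$ unless otherwise stated.

\subsection*{The first-order system}

\begin{lemma}[The system for $V$]\label{lem:system}
Let $u\in C^1(\Omega;\R^m)$ be a weak solution of \eqref{eq:main} with $g\in L^\infty_{\loc}$, let
$G=\Omega\setminus Z$, and let $V$ be given by \eqref{eq:V}. Then $V\in W^{1,2}_{\loc}(G)$,
$|V|^2=|Du|^p$ and, a.e.\ in $G$,
\begin{equation}\label{eq:system}
\db V=\mu\overline V+E,\qquad \mu=-\kappa\,\partial\log|V|,\qquad
\frac{|E|}{|V|}=\frac{|g|}{2|Du|^{p-1}} .
\end{equation}
\end{lemma}

\begin{proof}
Near a point of $G$, the matrix $Du$ stays in a ball on which $\xi\mapsto|\xi|^{p-2}\xi$ is Lipschitz and
strongly monotone. Difference quotients therefore give $u\in W^{2,2}_{\loc}(G)$.

Let $w=|Du|^{(p-2)/2}=|V|^\kappa$. The equation and the symmetry of second derivatives read
\[
\mathrm{Re}\,\db(wV)=-\frac g2,\qquad \mathrm{Im}\,\db(V/w)=0 .
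\]
With $X=(\db\log w)V$, this means $\mathrm{Re}\,\db V=-\mathrm{Re}\,X-g/(2w)$ and
$\mathrm{Im}\,\db V=\mathrm{Im}\,X$. Hence $\db V=-\overline X-g/(2w)$, which is \eqref{eq:system}.
\end{proof}

\subsection*{The Levi form}

Let $\Av[\,\cdot\,]$ denote the mean over $t\in[0,2\pi]$. For $Y\in\C^n$ set
\[
\nu=|Y|^2,\qquad q=Y\cdot Y,\qquad \omega=\sqrt{\nu^2-|q|^2},
\]
\[
\lambda=\nu^2-|q|^2\sin^2t=\nu^2\cos^2t+\omega^2\sin^2t .
\]
Assume $\omega>0$. Then $\Av[1/\lambda]=1/(\nu\omega)$. The vectors $\overline Y$ and
$(\nu Y-q\overline Y)/\omega$ are orthogonal, and both have squared length $\nu$. For $W\in\C^n$, let
$W^\perp$ be the component of $W$ orthogonal to these two vectors, and set
\[
\xi_0=\langle W,\overline Y\rangle,\qquad \xi_1=\langle W,Y\rangle,\qquad
\xi_2=\Big\langle W,\frac{\nu Y-q\overline Y}\omega\Big\rangle=\frac{\nu\xi_1-\bar q\,\xi_0}\omega .
\]
Thus
\begin{equation}\label{eq:pyth}
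\nu|W|^2=|\xi_0|^2+|\xi_2|^2+\nu|W^\perp|^2 .
\end{equation}
Given $h\in C^2([0,\infty))$, put $\psi(\lambda)=\lambda h'(\lambda)$ and
\[
\Pi(Y)=\Av[h(\lambda)],\qquad P(W)=\sum_j\frac{\partial\Pi}{\partial Y_j}W_j,\qquad
\cL(W)=\sum_{j,k}\frac{\partial^2\Pi}{\partial Y_j\partial\overline Y_k}W_j\overline W_k .
\]

\begin{lemma}[Diagonalisation of the Levi form]\label{lem:levi}
At every $Y$ with $\omega>0$,
\begin{align}
P(W)&=2\,\Av\Big[\frac\psi\lambda\big(\nu\xi_1\cos^2t+\omega\xi_2\sin^2t\big)\Big],\label{eq:P}\\
\cL(W)&=4\,\Av\big[\psi'\big(|\xi_1|^2\cos^2t+|\xi_2|^2\sin^2t\big)\big]
+2\nu\,\Av\Big[\frac\psi\lambda\Big]|W^\perp|^2 .\label{eq:L}
\end{align}
\end{lemma}

\begin{proof}
Write $\mathsf c=\cos^2t$ and $\mathsf s=\sin^2t$. The complex derivative of $\lambda$ in the direction
$W$ is
\[
2\nu\xi_1-2\mathsf s\,\bar q\,\xi_0=2(\mathsf c\,\nu\xi_1+\mathsf s\,\omega\xi_2),
\]
which gives \eqref{eq:P}. By \eqref{eq:pyth}, the Levi form of $\lambda$ is
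\[
2|\xi_1|^2+2\nu|W|^2-4\mathsf s|\xi_0|^2
=2\big(|\xi_1|^2+|\xi_2|^2+\nu|W^\perp|^2\big)+2(\mathsf c-\mathsf s)|\xi_0|^2 .
\]
Since $\mathsf c-\mathsf s=(\sin t\cos t)'$ and $\partial_t\lambda=-2|q|^2\sin t\cos t$, an integration by
parts in $t$ gives
\begin{equation}\label{eq:parts}
\Av\big[(\mathsf c-\mathsf s)h'\big]=2|q|^2\,\Av[\mathsf{cs}\,h''] .
\end{equation}
Moreover $|q|^2|\xi_0|^2=|\nu\xi_1-\omega\xi_2|^2$ and
\[
|\mathsf c\,\nu\xi_1+\mathsf s\,\omega\xi_2|^2+\mathsf{cs}\,|\nu\xi_1-\omega\xi_2|^2
=\mathsf c\,\nu^2|\xi_1|^2+\mathsf s\,\omega^2|\xi_2|^2 .
\]
The chain rule therefore yields
\[
\cL(W)=\Av[2h'+4\mathsf c\,\nu^2h'']\,|\xi_1|^2+\Av[2h'+4\mathsf s\,\omega^2h'']\,|\xi_2|^2
+2\nu\,\Av[h']\,|W^\perp|^2 .
\]
Now substitute $\nu^2=\lambda+\mathsf s|q|^2$ in the first mean and $\omega^2=\lambda-\mathsf c|q|^2$ in
the second. By \eqref{eq:parts}, these means equal $4\Av[\mathsf c(h'+\lambda h'')]$ and
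$4\Av[\mathsf s(h'+\lambda h'')]$. As $\psi'=h'+\lambda h''$, this is \eqref{eq:L}.
\end{proof}

The essential feature of \eqref{eq:L} is the absence of a mixed term in $\xi_1,\xi_2$. The direction
$W=\overline Y$, which appears in \eqref{eq:system}, has $\xi_2=0$ and $W^\perp=0$. It is therefore seen
only through $\xi_1$, the quantity that also measures the variation of $|Y|$.

\subsection*{The choice of the weight}

For $0<\eps\leq1$ and $b>0$ we take, from now on,
\[
\psi=\lambda^\eps\Big(1-\frac b\lambda\Big)_+^2,\qquad h(\lambda)=\int_0^\lambda\frac{\psi(y)}y\,dy ,
\]
and we set
\[
\phi=\lambda^\eps\Big(1-\frac b\lambda\Big)_+,\qquad \Phi=\Av[\phi]\leq\nu^{2\eps},\qquad
a=4\,\Av[\psi'\cos^2t].
\]
The coefficients of $P$ are $C^1$ functions of $(Y,b)$. The quantities $P$, $\partial_bP$, $\cL$ and
$\Phi$ vanish when $\nu^2\leq b$. By \eqref{eq:L}, $\cL^{1/2}$ is a seminorm.

\begin{lemma}[Bounds for the potential]\label{lem:bounds}
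At every $Y$ with $\omega>0$,
\begin{gather}
a|\xi_1|^2\leq\cL(W)\leq\frac{10\,\Phi}\omega|W|^2,\qquad \cL(\overline Y)\leq a\nu^2,\label{eq:b1}\\
a\nu^2\geq2\eps\Phi,\qquad\mbox{and}\qquad a\nu^2\geq\Phi\quad\mbox{if }\nu^2\leq4b,\label{eq:b2}\\
|P(W)|^2\leq\frac{\nu^{2\eps}}\eps\,\cL(W),\qquad |P(W)|\leq4\nu^{2\eps}\frac{|W|}{|Y|},\label{eq:b3}\\
|b\,\partial_bP(W)|^2\leq\frac{2b\,\nu^{2\eps}}{\nu\omega}\,\cL(W).\label{eq:b4}
\end{gather}
\end{lemma}

\begin{proof}
For $\lambda>b$ we have $\lambda\psi'=\phi\,\big(\eps(1-b/\lambda)+2b/\lambda\big)$. Hence
\begin{equation}\label{eq:psi}
\psi\leq\phi,\qquad \eps\phi\leq\lambda\psi'\leq2\phi,\qquad
0\leq-b\,\partial_b\psi=\frac{2b}\lambda\phi\leq\lambda\psi' .
\end{equation}
Both $\lambda$ and $\phi$ are nondecreasing functions of $\cos^2t$. Chebyshev's inequality for monotone
functions gives
\[
\Av[\phi\cos^2t]\geq\frac\Phi2,\qquad \Av\Big[\frac\phi\lambda\Big]\leq\frac\Phi{\nu\omega}.
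\]
Since $|\xi_1|^2,|\xi_2|^2\leq\nu|W|^2$, formula \eqref{eq:L} gives
$\cL(W)\leq10\nu\,\Av[\phi/\lambda]\,|W|^2$. It also gives $\cL(W)\geq a|\xi_1|^2$ and
$\cL(\overline Y)=a|q|^2$. This proves \eqref{eq:b1}.

By \eqref{eq:psi} and $\lambda\leq\nu^2$, we have $\psi'\geq\eps\phi/\nu^2$, and also
$\psi'\geq\phi/(2\nu^2)$ if $\nu^2\leq4b$. This proves \eqref{eq:b2}.

Next, by the Cauchy--Schwarz inequality,
\[
|\nu\xi_1\cos^2t+\omega\xi_2\sin^2t|^2\leq\lambda\big(|\xi_1|^2\cos^2t+|\xi_2|^2\sin^2t\big).
\]
Applying it once more, to the mean in \eqref{eq:P}, we get
\[
|P(W)|^2\leq\Av\Big[\frac{\psi^2}{\lambda\psi'}\Big]\cL(W),\qquad
|b\,\partial_bP(W)|^2\leq\Av\Big[\frac{(b\,\partial_b\psi)^2}{\lambda\psi'}\Big]\cL(W),
\]
the quotients being zero for $\lambda\leq b$. By \eqref{eq:psi}, the two means are at most $\Phi/\eps$
and $2b\Phi/(\nu\omega)$. This proves \eqref{eq:b4} and the first part of \eqref{eq:b3}. The second part
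follows from \eqref{eq:P}, because $\Av[\nu\cos^2t/\lambda]\leq1/\nu$ and
$\Av[\omega\sin^2t/\lambda]\leq1/\nu$.
\end{proof}

\section{The energy estimates}
\label{sec:energy}

Let $u$, $G$ and $V$ be as in Lemma \ref{lem:system}. Let $v$ be either $|u|$ or $0$, so that $v$ is
locally Lipschitz and $|\nabla v|\leq|Du|$. Set
\[
R=\max\{|Du|^{2p},4v^{2p}\},\qquad \Sigma=\{R=0\},
\]
\[
\cD=\{|Du|>v\},\qquad \cT=\{|Du|^{2p}>4v^{2p}\}\subset\cD,\qquad
\Gamma=\frac{|g|}{|Du|^{p-1}}+\mathbf 1_{\{v>0\}}\quad\mbox{on }\cD .
\]
The function $R$ is continuous and belongs to $W^{1,2}_{\loc}(\Omega\setminus\Sigma)$. Outside $\cT$ we
have $R=4v^{2p}$ and $|\nabla v|\leq2v$, so that
\begin{equation}\label{eq:offT}
|\nabla\log R|\leq4p\qquad\mbox{a.e.\ in }\Omega\setminus(\Sigma\cup\cT).
\end{equation}

The first estimate below gives weak unique continuation and regularity. The second is needed for the
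order of vanishing and for discreteness.

\begin{prop}[Estimates uniform in the exponent]\label{prop:energy}
There are $C,\theta_0>0$, depending only on $p$, such that the following holds for all $0<\eps\leq1$ and
$\eta\in C_c^\infty(\Omega)$.
\begin{enumerate}
\item[(i)] We have
\begin{equation}\label{eq:E1}
\eps^2\int_\cT\eta^2R^\eps|\nabla\log R|^2\leq C\int_\cD\big(|\nabla\eta|^2+\eta^2\Gamma^2\big)R^\eps .
\end{equation}
\item[(ii)] Let $0<\theta\leq\theta_0$. Let $d:\Omega\setminus\Sigma\to[0,1]$ be continuous, of class
$W^{1,2}_{\loc}$, with $|\nabla d|\leq2d\,|\nabla\log R|$. Then
\begin{equation}\label{eq:E2}
\begin{split}
\eps\int_\cT\eta^2R^\eps|\nabla\log R|^2\leq{}&
C\int_\cD|\eta\nabla\eta|\,R^\eps\Big(\frac{|\nabla V|}{|V|}+|\nabla\log R|\Big)\\
&+C\theta\int_{\cT\cap\{d>\eps\}}\eta^2d\,R^\eps|\nabla\log R|^2
+\frac C\theta\int_\cD\frac{\eta^2\,\Gamma^2R^\eps}{\max\{\eps,d\}} .
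\end{split}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $d$ be as in (ii) and $0<\theta\leq\frac12$. Fix $\tau>0$ and set
\[
\delta=\theta\max\{\eps,d\},\qquad b=\tau+v^{2p}.
\]
Note that $|\nabla\delta|\leq2\delta|\nabla\log R|$.

\emph{A perturbation of $V$.} The upper bound in \eqref{eq:b1} degenerates as $\omega\to0$, that is, near
gradient matrices of rank one. To stay away from these we consider, on $G$,
\[
Y=\big(\sqrt{1-2\delta^2}\,V,\ \delta V,\ i\delta V\big)\in\C^{3m}.
\]
Then $\nu=|Y|^2=|V|^2=|Du|^p$ and $q=(1-2\delta^2)\,V\cdot V$. Consequently
\begin{equation}\label{eq:omega}
\omega\geq\delta\nu .
\end{equation}
By \eqref{eq:system}, with the same $\mu=-\kappa\,\partial\nu/(2\nu)$,
\begin{equation}\label{eq:Y}
\db Y=\mu\overline Y+\tilde E,\qquad
|\tilde E|\leq|E|+\big(2\delta|\mu|+C|\nabla\delta|\big)|V| .
\end{equation}
Here $2\delta|\mu||V|$ accounts for the third block, since $\overline{i\delta V}=-i\delta\overline V$.

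From now on $P,\cL,\Phi,a$ are evaluated at $(Y(z),b(z))$. They vanish outside $\{\nu^2>b\}\subset\cD$.
The intersection of this set with the support of $\eta$ has compact closure in $G$. All integrals
involving them are taken over this intersection, and are finite.

\emph{The pointwise inequality.} Set $S=\cL(\partial Y)^{1/2}+\cL(\db Y)^{1/2}$. Since
$\partial\nu=\langle\partial Y,Y\rangle+\overline{\langle\db Y,Y\rangle}$, the first bound in
\eqref{eq:b1} gives
\begin{equation}\label{eq:S}
\sqrt a\,|\partial\nu|\leq S .
\end{equation}
By \eqref{eq:Y}, \eqref{eq:b1} and \eqref{eq:S},
\[
\cL(\db Y)^{1/2}\leq|\mu|\sqrt a\,\nu+\cL(\tilde E)^{1/2}\leq\frac{|\kappa|}2\,S+\cL(\tilde E)^{1/2}.
\]
Therefore
\begin{equation}\label{eq:qr}
\cL(\partial Y)-\cL(\db Y)=S\big(S-2\cL(\db Y)^{1/2}\big)
\geq\frac{1-|\kappa|}2\,S^2-\frac2{1-|\kappa|}\,\cL(\tilde E).
\end{equation}
Since $|\partial\nu|=\frac12|\nabla\nu|$, it also follows from \eqref{eq:S} and \eqref{eq:b2} that
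\begin{equation}\label{eq:coerc}
S^2\geq\frac\eps2\,\Phi\,|\nabla\log\nu|^2,\qquad\mbox{and}\qquad
S^2\geq\frac14\,\Phi\,|\nabla\log\nu|^2\quad\mbox{on }\cD\setminus\cT,
\end{equation}
because $\nu^2\leq4b$ outside $\cT$.

\emph{Integration by parts.} Let $P_j$ be the coefficients of $P$. The function $\eta^2P_j$ is in
$W^{1,2}$ and has compact support in $G$. Hence
\[
\sum_j\int\Big(\db(\eta^2P_j)\,\partial Y_j-\partial(\eta^2P_j)\,\db Y_j\Big)=0 .
\]
When we expand by the chain rule, the terms containing $\partial^2\Pi/\partial Y_j\partial Y_k$ cancel by
symmetry. We are left with
\[
\begin{split}
\int\eta^2\big(\cL(\partial Y)-\cL(\db Y)\big)={}&
\int\Big(\partial(\eta^2)\,P(\db Y)-\db(\eta^2)\,P(\partial Y)\Big)\\
&+\int\eta^2\Big(\partial b\,(\partial_bP)(\db Y)-\db b\,(\partial_bP)(\partial Y)\Big).
\end{split}
\]
Put $\mathcal P=|P(\partial Y)|+|P(\db Y)|$. By \eqref{eq:qr}, \eqref{eq:b4} and Young's inequality,
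\begin{equation}\label{eq:step}
\int\eta^2S^2\leq C\int|\eta\nabla\eta|\,\mathcal P
+C\int_{\{\nu^2>b\}}\eta^2\Big(\cL(\tilde E)+\frac{b\,\nu^{2\eps}}{\nu\omega}\,|\nabla\log b|^2\Big).
\end{equation}

\emph{The error terms.} We have $|\nabla b|\leq2p\,v^{2p-1}|Du|$. Thus, on $\{\nu^2>b\}$,
\[
|\nabla\log b|^2\leq4p^2\Big(\frac{\nu^2}b\Big)^{1/p}\mathbf 1_{\{v>0\}}
\leq4p^2\,\frac{\nu^2}b\,\Gamma^2 .
\]
By \eqref{eq:omega} and $\nu^2\leq R$, the last term in the bracket of \eqref{eq:step} is at most
$CR^\eps\Gamma^2/\delta$. By \eqref{eq:b1}, \eqref{eq:omega} and \eqref{eq:Y},
\[
\cL(\tilde E)\leq C\,\frac{R^\eps\Gamma^2}\delta+CQ,\qquad
Q=\delta\,\Phi\,\big(|\nabla\log\nu|^2+|\nabla\log R|^2\big).
\]
On $\cD\setminus\cT$ we have $\Gamma\geq1$. There \eqref{eq:offT} and \eqref{eq:coerc} give
$Q\leq4\theta S^2+CR^\eps\Gamma^2/\delta$. On $\cT$ we have $R=\nu^2$. Hence \eqref{eq:coerc} gives
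$Q\leq10\,\theta S^2$ on $\cT\cap\{d\leq\eps\}$, while $Q\leq2\theta d\,R^\eps|\nabla\log R|^2$ on
$\cT\cap\{d>\eps\}$. For $\theta\leq\theta_0(p)$ the multiples of $\theta S^2$ can be absorbed, and we
arrive at
\begin{equation}\label{eq:master}
\int\eta^2S^2\leq C\int|\eta\nabla\eta|\,\mathcal P+C\int_\cD\frac{\eta^2\Gamma^2R^\eps}\delta
+C\theta\int_{\cT\cap\{d>\eps\}}\eta^2d\,R^\eps|\nabla\log R|^2 .
\end{equation}

\emph{Conclusion.} At a point of $\cT$, for half of the angles $t$ we have
$\lambda\geq\nu^2/2>2v^{2p}$. Hence $\liminf_{\tau\to0}\Phi\geq R^\eps/8$ on $\cT$. By \eqref{eq:coerc}
and Fatou's lemma,
\[
\eps\int_\cT\eta^2R^\eps|\nabla\log R|^2\leq C\liminf_{\tau\to0}\int\eta^2S^2 .
\]
For (i), take $d=0$ and $\theta=\theta_0$ in \eqref{eq:master}. The first bound in \eqref{eq:b3} gives
$\mathcal P\leq\eps^{-1/2}R^{\eps/2}S$, and Young's inequality yields \eqref{eq:E1}. For (ii), use instead
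the second bound in \eqref{eq:b3}, together with $|\nabla Y|\leq|\nabla V|+C|V||\nabla\log R|$.
\end{proof}

\section{Unique continuation in the plane}
\label{sec:uc}

Let $u$ be as in Theorem \ref{thm:plane}. For parts (i) and (ii) we take $v=|u|$, so that
$\Sigma=\Sigma_0$. For part (iii) we take $v=0$, so that $\Sigma=Z$. In both cases $R\not\equiv0$, and
$\Gamma\leq2K+1$ on $\cD$.

\begin{lemma}[Weak unique continuation]\label{lem:weak}
The set $\Sigma$ has measure zero. For every $z_0\in\Omega$, almost every small circle centred at $z_0$
is disjoint from $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:E1} and \eqref{eq:offT}, the functions $\max\{R,\tau\}^{\eps/2}$ are bounded in
$W^{1,2}_{\loc}(\Omega)$, uniformly for $\eps,\tau\in(0,1]$. Letting $\tau\to0$, we see that the same is
true of $R^{\eps/2}$. As $\eps\to0$, these functions converge at every point to
$\mathbf 1_{\Omega\setminus\Sigma}$, which therefore belongs to $W^{1,2}_{\loc}(\Omega)$. A characteristic
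function in this space is a.e.\ constant, since $\Omega$ is connected. As $\Omega\setminus\Sigma$ is open
and nonempty, $|\Sigma|=0$.

By Fatou's lemma, for almost every small $r$ a subsequence of $(R^{1/j})_j$ is bounded in
$W^{1,2}(\partial B_r(z_0))$, hence equicontinuous on this circle. Its pointwise limit
$\mathbf 1_{\Omega\setminus\Sigma}$ is then continuous on the circle. For almost every $r$ it also equals
$1$ almost everywhere there, and hence everywhere.
\end{proof}

The next lemma says that $\log R$ carries no more energy than a sum of finitely many logarithmic poles.

\begin{lemma}[Linear growth of the energy]\label{lem:linear}
Every $z_0\in\Omega$ is the centre of a disc $B\subset\subset\Omega$, with
$\partial B\cap\Sigma=\emptyset$, that has the following property. Let
\[
\ell=\log\frac{\max_{\overline B}R}R\in[0,\infty],\qquad I(k)=\int_{B\cap\{\ell<k\}}|\nabla\ell|^2 .
\]
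Then there is $\Lambda_0$ such that $I(k)\leq\Lambda_0k$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ bound $\Gamma$ in a fixed neighbourhood of $z_0$. By Lemma \ref{lem:weak}, there are
arbitrarily small discs $B$ centred at $z_0$ such that $R>0$ on a closed annulus
$\overline B\setminus B'$. The size of $B$ is fixed at the end of the proof. Take
$\eta\in C_c^\infty(B;[0,1])$ with $\eta=1$ on $B'$, and set $\ell_0=\max_{\partial B}\ell$. Note that
$\min\{\ell,k\}\in W^{1,2}(B)$ for every $k$.

Fix $k_0\geq1$ and let
\[
\Lambda=\max\Big\{1+2\ell_0,\ \sup_{1\leq k\leq k_0}\frac{I(k)}k\Big\}<\infty .
\]
We must bound $\Lambda$ independently of $k_0$. For $1\leq k\leq k_0$, apply \eqref{eq:E2} in $B$ with
\[
\eps=\frac1k,\qquad d=\Lambda^{1/2}(\Lambda+\ell)^{-3/2},
\]
and divide by $(\max_{\overline B}R)^\eps$. This replaces $R^\eps$ by $e^{-\ell/k}$. The function $d$ is
admissible because $\Lambda\geq1$. Since $d\leq1/(\Lambda+\ell)$, we have $\{d>\eps\}\subset\{\ell<k\}$.

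On $\cD$ we have $R\leq4|Du|^{2p}$, so $\cD\cap(\overline B\setminus B')$ has compact closure in $G$. The
first term on the right of \eqref{eq:E2} is thus bounded independently of $k$, $k_0$ and $\theta$. By
\eqref{eq:offT}, so is the part of $I(k)$ that comes from outside $\cT\cap B'$. Therefore
\begin{equation}\label{eq:loop}
\frac{I(k)}k\leq C_0+C\theta\int_{B\cap\{\ell<k\}}d\,|\nabla\ell|^2
+\frac{C\,\Gamma_0^2}\theta\int_B\min\Big\{k,\frac1d\Big\},
\end{equation}
with $C_0$ independent of $k$ and $k_0$.

To estimate the first integral, split it according to $2^j\Lambda\leq\Lambda+\ell<2^{j+1}\Lambda$:
\[
\int_{B\cap\{\ell<k\}}d\,|\nabla\ell|^2
\leq\sum_{j\geq0}\frac{2^{-3j/2}}\Lambda\,I\big(\min\{k,2^{j+1}\Lambda\}\big)\leq C\Lambda .
\]
For the second integral, we have
\[
\min\Big\{k,\frac1d\Big\}\leq C\Lambda+C\Lambda^{-1/2}\min\{\ell,k\}^{3/2}.
\]
Indeed, this is clear if $\ell\leq k$, and otherwise it follows from
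$k\leq\Lambda+\Lambda^{-1/2}k^{3/2}$. Let $\Lambda\leq y\leq k$. The function
$f=(\min\{\ell,y\}-\ell_0)_+$ belongs to $W_0^{1,2}(B)$, and $f\geq y/2$ on $\{\ell>y\}$. The Sobolev
inequality $\int_Bf^4\leq C|B|\big(\int_B|\nabla f|^2\big)^2$ gives
\[
|B\cap\{\ell>y\}|\leq C|B|\,\frac{I(y)^2}{y^4}\leq C|B|\,\frac{\Lambda^2}{y^2}.
\]
Integrating in $y$, we get $\int_B\min\{\ell,k\}^{3/2}\leq C|B|\Lambda^{3/2}$. The second integral in
\eqref{eq:loop} is thus at most $C|B|\Lambda$, and
\[
\frac{I(k)}k\leq C_0+C\Big(\theta+\frac{\Gamma_0^2\,|B|}\theta\Big)\Lambda ,
\]
where $C$ depends only on $p$. Choose first $\theta$ and then $B$ so that the coefficient of $\Lambda$ is
at most $\frac12$. Taking the supremum over $k$, we find $\Lambda\leq\max\{1+2\ell_0,2C_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $z_0\in\Omega$, and let $B=B_r(z_0)$, $\ell$ and $\Lambda_0$ be as in Lemma \ref{lem:linear}. We use
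the capacity of an annulus: if a continuous function in $W^{1,2}$ is at least $k$ on the inner circle, of
radius $\rho_1$, and at most $k'<k$ on the outer one, of radius $\rho_2$, then its Dirichlet integral is
at least $2\pi(k-k')^2/\log(\rho_2/\rho_1)$.

(i) and (iii). Let $z_1,\dots,z_J$ be distinct points of $\Sigma\cap B$. By Lemma \ref{lem:weak}, we can
choose disjoint discs $B_{r_j}(z_j)\subset B$ on whose boundaries $\ell\leq\ell_1$, for some finite
$\ell_1$. Since $u\in C^{1,\alpha}(\overline B)$, we have $R(z)\leq C_1|z-z_j|^\gamma$ with
$\gamma=2p\alpha$. Hence $\ell\geq k$ on the discs of radius $c_1e^{-k/\gamma}$ about the points $z_j$,
where $c_1>0$ does not depend on $k$. The capacity bound for $\min\{\ell,k\}$ gives, for $k$ large,
\[
\Lambda_0k\geq I(k)\geq\sum_{j=1}^J\frac{2\pi(k-\ell_1)^2}{k/\gamma+\log(r_j/c_1)} .
\]
Letting $k\to\infty$, we obtain $J\leq\Lambda_0/(2\pi\gamma)$. So $\Sigma\cap B$ is finite, and $\Sigma$
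is discrete. Finally, $Du=0$ a.e.\ on $\{u=0\}$, so the latter set has measure zero.

(ii) For $0<\rho<r$ let $k=\min_{\overline{B_\rho(z_0)}}\ell$, and let $\ell_0=\max_{\partial B}\ell$. If
$k\geq1+2\ell_0$, the capacity bound gives
\[
\Lambda_0k\geq\frac{2\pi(k/2)^2}{\log(r/\rho)},\qquad\mbox{that is}\qquad
k\leq\frac{2\Lambda_0}\pi\log\frac r\rho .
\]
Hence there are $c,M_1>0$ such that $\sup_{B_\rho(z_0)}(|u|+|Du|)\geq c\rho^{M_1}$ for small $\rho$. By
Taylor's formula, for $0<y\leq\rho$ and a constant $C_2$ depending on $u$,
\[
\sup_{B_\rho(z_0)}|Du|\leq C_2\Big(\frac1y\sup_{B_{2\rho}(z_0)}|u|+y^\alpha\Big).
\]
Take $y=\rho^{M_2}$ with $M_2\geq1$ and $\alpha M_2>M_1$. Then
$\sup_{B_{2\rho}(z_0)}|u|\geq c'\rho^{M_1+M_2}$ for small $\rho$. As $u$ is Lipschitz on $B$, half of this
lower bound holds on a disc of radius $c''\rho^{M_1+M_2}$ contained in $B_{3\rho}(z_0)$. This gives (ii).
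\end{proof}

\begin{proof}[Proof of the Corollary]
(i) Outside $Z$ the system is elliptic and analytic, so $u$ is real analytic there by Schauder theory and
Morrey's theorem \cite{Mo}. By Theorem \ref{thm:plane}(iii), either $u$ is constant or $Z$ is discrete.
The complement of a discrete set in a planar domain is connected, and the second assertion follows by
analytic continuation.

(ii) Embed the target isometrically in some $\R^m$, with second fundamental form $\mathrm{II}$. In
isothermal coordinates, where the metric is $e^{2\varphi}|dz|^2$, the equation is
\[
\div\big(e^{(2-p)\varphi}|Du|^{p-2}Du\big)
=e^{(2-p)\varphi}|Du|^{p-2}\sum_i\mathrm{II}(u)(u_{x_i},u_{x_i}).
\]
This is \eqref{eq:main} with $|g|\leq K|Du|^{p-1}$ and $K$ locally bounded. By Theorem
\ref{thm:plane}(iii), on each coordinate disc $u$ is constant or has a discrete critical set. The set of
points near which $u$ is constant is therefore open and closed, hence empty.
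\end{proof}

\section{Regularity of the stress field}
\label{sec:reg}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Assume first that $g$ is locally bounded, so that $u\in C^1$. Take $v=0$. Then $\cT=\cD=G$,
$R=|Du|^{2p}=|V|^4$ and $\Gamma=|g|/|Du|^{p-1}$. Let $0<s\leq p$ and $\eps=s/p$. Let $\chi$ be a fixed
smooth function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
\[
\Psi_\tau=\eta\,\chi\Big(\frac{|V|}\tau\Big)|V|^{2\eps-1}V .
\]
This map is in $W^{1,2}$ and has compact support in $G$, so
$\int|\nabla\Psi_\tau|^2=4\int|\db\Psi_\tau|^2$. By \eqref{eq:system},
\[
|\db\Psi_\tau|\leq CR^{\eps/2}\big(|\nabla\eta|+|\eta||\nabla\log R|+|\eta|\,\Gamma\big).
\]
As $\tau\to0$, $\Psi_\tau$ converges uniformly to $\eta|Du|^{s-1}(u_{x_1}-iu_{x_2})$. By \eqref{eq:E1},
\begin{equation}\label{eq:second}
\int_\Omega\big|\nabla\big(\eta|Du|^{s-1}Du\big)\big|^2
\leq\frac C{s^2}\int_G\Big(|\nabla\eta|^2+\frac{\eta^2|g|^2}{|Du|^{2p-2}}\Big)|Du|^{2s},
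\end{equation}
whenever the right-hand side is finite.

(ii) If $g=0$, then \eqref{eq:second} proves the regularity for $s\leq p$, and \eqref{eq:E1} is
\eqref{eq:cacc}. Larger values of $s$ follow by the chain rule, as $Du$ is locally bounded.

(i) Let $B\subset\subset\Omega$ be a disc and let $g_j$ be bounded functions converging to $g$ in
$L^2(B)$. Let $u_j\in u+W_0^{1,p}(B)$ solve $-\Delta_pu_j=g_j$. In the plane
$W^{1,p}_0(B)\subset L^2(B)$, so the monotonicity of the $p$-Laplacian gives $u_j\to u$ in $W^{1,p}(B)$.
Thus $\sigma_j=|Du_j|^{p-2}Du_j$ converges to $|Du|^{p-2}Du$ in $L^{p'}(B)$, where $p'=p/(p-1)$.

Apply \eqref{eq:second} to $u_j$, with $s=p-1$ and $\eta=\zeta^2$, where $\zeta\in C_c^\infty(B;[0,1])$.
With constants now depending also on $\zeta$ and $B$, the H\"older and Sobolev inequalities give
\[
\begin{split}
\|\nabla(\eta\sigma_j)\|_{L^2}^2&\leq C\|g_j\|_{L^2}^2+C\int_B\eta\,|\sigma_j|^2
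\leq C\|g_j\|_{L^2}^2+C\|\eta\sigma_j\|_{L^p}\|\sigma_j\|_{L^{p'}}\\
&\leq C\|g_j\|_{L^2}^2+C\|\nabla(\eta\sigma_j)\|_{L^2}\|\sigma_j\|_{L^{p'}} .
\end{split}
\]
So $\eta\sigma_j$ is bounded in $W^{1,2}(B)$, and its limit belongs to this space.
\end{proof}

\section{Axial symmetry}
\label{sec:axial}

\begin{proof}[Proof of Theorem \ref{thm:axial}]
Let $\mathcal M\subset\{r>0\}$ be the image of $\Omega\setminus A$ under $x\mapsto(|x'|,x_N)$. It is open.
It is also connected, because $A$ has codimension at least two. The profile $U$ is of class
$C^{1,\alpha}_{\loc}$ on $\mathcal M$, is not identically zero, and satisfies $|DU|=|Du|$.

For $\varphi\in C_c^\infty(\mathcal M;\R^m)$, test \eqref{eq:main} with $r^{2-N}\varphi(r,x_N)$ and
integrate in cylindrical coordinates. This shows that, weakly in $\mathcal M$,
\[
-\Delta_pU=\bar g+\frac{N-2}r\,|DU|^{p-2}\partial_rU ,
\]
where $\bar g$ is the mean of $g$ over the orbits. The right-hand side satisfies \eqref{eq:growth} on
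$\mathcal M$, with $U$ in place of $u$. Hence Theorem \ref{thm:plane} applies to $U$.

The orbits in $\Sigma_0\setminus A$ correspond to the common zeros of $U$ and $DU$, which form a discrete
subset of $\mathcal M$. This gives the first two assertions. Finally, the projection onto $\mathcal M$
maps a small ball centred at a point of $\Omega\setminus A$ onto the disc of the same radius. So a zero of
infinite order of $u$ would be a zero of infinite order of $U$, which Theorem \ref{thm:plane}(ii)
excludes.
\end{proof}

\section{A Liouville-type theorem}
\label{sec:nonex}

We follow the scheme of \cite{EL,MW,FMW,M2}: a Pohozaev identity shows that the solution extends by zero,
and unique continuation is applied to the extension.

\begin{proof}[Proof of Theorem \ref{thm:nonex}]
Let $g=\nabla F(u)$. The odd extensions of $u$ and $g$ satisfy \eqref{eq:main} in $\R^N$, with a locally
bounded right-hand side. Hence $u\in C^{1,\alpha}_{\loc}(\overline H)$.

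By convexity, $u$ minimises $w\mapsto\int\big(\frac1p|Dw|^p-g\cdot w\big)$ with respect to compactly
supported perturbations. Compare $u$ with $u(x+tX(x))$, where $X\in C_c^\infty(H;\R^N)$, and differentiate
at $t=0$. Since $g\cdot u_{x_j}=\partial_j(F(u))$, we find that the tensor
\[
T_{ij}=|Du|^{p-2}\,u_{x_i}\cdot u_{x_j}-\Big(\frac{|Du|^p}p-F(u)\Big)\delta_{ij}
\]
is divergence free in $H$. It is continuous on $\overline H$ and belongs to $L^1(H)$. On $\partial H$ we
have $T_{NN}=(1-\frac1p)|Du|^p$. Therefore, for $\zeta\in C_c^\infty(\R^N)$,
\[
\Big(1-\frac1p\Big)\int_{\partial H}\zeta\,|Du|^p=-\int_H\sum_iT_{iN}\,\partial_i\zeta .
\]
Take $\zeta=\zeta_0(x/\rho)$, with $\zeta_0\geq0$ equal to $1$ near the origin, and let $\rho\to\infty$.
The right-hand side tends to zero, so $Du=0$ on $\partial H$.

The extension of $u$ by zero is then a $C^{1,\alpha}_{\loc}$ weak solution of the same system in $\R^N$,
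and it vanishes on $\{x_N<0\}$. Condition \eqref{eq:growth} holds with $K=C|u|^{p^*-p}$. Theorem
\ref{thm:plane} if $N=2$, and Theorem \ref{thm:axial} if $N\geq3$, give $u\equiv0$.
\end{proof}

\end{document}
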